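\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{gibbs}{Gibbs measure problem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\mm}{\mathsf{m}}
\newcommand{\Tc}{\mathcal{T}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\ad}{\operatorname{ad}}

\title{Three-wave interactions, elastic rods, and white noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study semilinear symmetric hyperbolic systems in one space dimension whose quadratic nonlinearity conserves energy and satisfies the null condition. This class contains the three-wave resonant interaction equations and the geometrically exact elastic rod. Its Gibbs measure is white noise, which is probabilistically critical as soon as three different wave speeds interact. For every system in the class, we construct a global flow which preserves white noise and prove a uniqueness theorem for it. Complete integrability is not used.
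\end{abstract}

\maketitle
\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

\subsection{Motivation}\label{sec:motivation}

Waves which travel along a line at different speeds and exchange energy through quadratic interactions are described by systems of the form
\begin{equation}\tag{H}\label{H}
\partial_t u + A\,\partial_x u = Ju + B(u,u), \qquad u\colon \R\times\T\to\R^d .
\end{equation}
Here $\T=\R/2\pi\mathbb Z$, the matrix $A$ is symmetric, the matrix $J$ is antisymmetric, and $B\colon\R^d\times\R^d\to\R^d$ is symmetric and bilinear. We always assume that
\begin{alignat}{2}
u\cdot B(u,u)&=0 &\qquad&\text{for all } u\in\R^d, \label{energy}\\
B(u,u)&=0 &&\text{for all eigenvectors $u$ of } A. \label{null}
\end{alignat}
The first condition gives the conservation of the energy $\frac12\int|u|^2\,dx$. The second is the null condition, which says that waves of the same speed do not interact with each other. We have two examples in mind.

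\smallskip
\emph{(a) The three-wave resonant interaction.} For distinct speeds $c_1,c_2,c_3$ and nonzero real $\gamma_1,\gamma_2,\gamma_3$, the complex envelopes of a resonant triad satisfy
\begin{equation}\label{3wave}
(\partial_t+c_i\partial_x)q_i=\gamma_i\,\overline{q_j}\,\overline{q_l},\qquad \{i,j,l\}=\{1,2,3\}.
\end{equation}
This is a basic model in plasma physics, optics, and fluid mechanics \cite{KRB79,ZM73}. Unless all $\gamma_i$ have the same sign, which is the explosive case, there are temperatures $T_i>0$ with $\sum_i\gamma_i/T_i=0$. For each such choice, the variables $T_i^{-1/2}q_i$ solve a system of the form \eqref{H} which satisfies \eqref{energy} and \eqref{null}.

\smallskip
\emph{(b) Elastic rods and anisotropic chiral fields.} Let $G$ be any Lie group, let $\mathbb I,\mathbb K\colon\mathfrak g\to\mathfrak g^*$ be symmetric and positive definite, and let $\Gamma_0\in\mathfrak g$. A map $g(t,x)\in G$ has velocity $V=g^{-1}\partial_tg$ and strain $\Gamma=g^{-1}\partial_xg-\Gamma_0$. The critical points of $\iint\langle \mathbb IV,V\rangle-\langle\mathbb K\Gamma,\Gamma\rangle$ satisfy
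\begin{equation}\label{rod}
\partial_t\mathbb IV-\ad_V^*\mathbb IV=\partial_x\mathbb K\Gamma-\ad^*_{\Gamma_0+\Gamma}\mathbb K\Gamma,
\qquad
\partial_t\Gamma=\partial_xV+[\Gamma_0+\Gamma,V].
\end{equation}
In the Euclidean norm $\langle \mathbb IV,V\rangle+\langle\mathbb K\Gamma,\Gamma\rangle$, this is a system of the form \eqref{H} which satisfies \eqref{energy}. An eigenvector of speed $c$ is characterized by $V=-c\Gamma$ and $\mathbb K\Gamma=c^2\mathbb I\Gamma$, and \eqref{null} follows. For $G=SE(3)$, we obtain the geometrically exact Cosserat rod \cite{Hod03,SMK88}, which has up to twelve characteristic speeds. If $\mathbb I=\mathbb K$ is bi-invariant and $\Gamma_0=0$, we obtain wave maps into $G$, which have only two.

\smallskip
The Gibbs measure of \eqref{H}, formally proportional to $\exp(-\frac12\int|u|^2\,dx)\,du$, is the law $\mu$ of an $\R^d$-valued white noise $\xi$. It is the Rayleigh--Jeans equilibrium in example (a) and the thermal equilibrium of the rod in example (b).

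\begin{gibbs}
Construct a global flow for \eqref{H} with initial data drawn from $\mu$, and prove that it preserves $\mu$.
\end{gibbs}

The difficulty is visible in the first Picard iterate. Two components $\xi_j,\xi_l$ of speeds $c_j\neq c_l$ contribute to the $k$-th Fourier mode of a component of speed $c_i$ through
\begin{equation}\label{firstiterate}
\sum_{q\in\mathbb Z}\widehat\xi_j(q)\,\widehat\xi_l(k-q)\int_0^te^{is((c_i-c_l)k+(c_l-c_j)q)}\,ds .
\end{equation}
For small $t>0$, the variance of \eqref{firstiterate} equals $2\pi t/|c_j-c_l|$ for every $k$. Thus the first iterate is exactly as rough as the data. If $c_i\in\{c_j,c_l\}$, the main contribution has one input at low frequency, and it can be viewed as a modulation of a linear wave. If the three speeds are different, then all three frequencies in the main contribution are comparable. In this case the problem is critical for the probabilistic scaling of Deng, Nahmod, and Yue \cite{DNY23}.

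\begin{theorem}[Informal version]
Every system \eqref{H} which satisfies \eqref{energy} and \eqref{null} has a canonical global flow for white noise data, both on the circle and on the line. This flow preserves white noise.
\end{theorem}

\subsection{Related works}

\subsubsection{Semilinear hyperbolic systems}
Tartar \cite{Tar81} observed that, under the null condition, the product of two waves can be estimated by using their characteristic coordinates as integration variables. This yields a solution theory in $L^1$; see \cite{AH96} for further results on global existence and blow-up. For the rod equations we refer to \cite{RL20} and to the recent preprint \cite{CP26}. White noise is not a measure, and it lies outside all of these theories.

\subsubsection{Gibbs measures for wave maps}
The two-speed case has been studied for wave maps. Bringmann, L\"uhrmann, and Staffilani \cite{BLS21} proved local well-posedness for Brownian data in any compact manifold. Brze\'zniak and Jendrej \cite{BJ22} constructed stationary weak limits of lattice approximations for spheres. The closest earlier result is due to Bringmann \cite{Bri23}, who solved the Gibbs measure problem for wave maps into compact Lie groups, that is, for the bi-invariant case of \eqref{rod}. Both \cite{BLS21} and \cite{Bri23} describe the solution in terms of modulated linear waves and smoother remainders. Such a description does not account for the term \eqref{firstiterate} when the three speeds are different.

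\subsubsection{Critical problems}
Most constructions of Gibbs dynamics follow Bourgain \cite{Bou94,Bou96} and combine a probabilistic local theory with the invariance of a truncated measure. For Schr\"odinger equations, the local theory now covers the subcritical range \cite{DNY22}. The critical results known to us rely on complete integrability. They include the invariance of white noise for KdV on the line by Killip, Murphy, and Vi\c{s}an \cite{KMV20}, and the recent preprint of Deya \cite{Dey26} on white noise for the cubic Schr\"odinger equation on the circle. Although \eqref{3wave} is integrable, no such structure is available for a general system \eqref{H}. To our knowledge, the Gibbs measure problem was open for \eqref{3wave}, for the rod, and for every other system \eqref{H} in which three different speeds interact.

\subsection{Main results and proof ideas}

A \emph{cutoff} is a real, even function $\rho\in C_c^\infty(\R)$ which equals one near the origin. For dyadic $N$, let $P_N$ be the Fourier multiplier with symbol $\rho(k/N)$. We consider the truncated system
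\begin{equation}\label{HN}
\partial_tu^N+A\,\partial_xu^N=Ju^N+P_NB(P_Nu^N,P_Nu^N),\qquad u^N(0)=\xi,
\end{equation}
and write $u^N(t)=\Phi^N_t\xi$. For a random distribution $f$, we set $\|f\|_*:=(\E\|f\|_{H^{-2}}^2)^{1/2}$.

\begin{theorem}[Global dynamics and invariance]\label{thm:main}
Assume \eqref{energy} and \eqref{null}.
\begin{enumerate}[label=(\roman*),leftmargin=9mm]
\item (Convergence) Almost surely, $u^N$ converges in $C([-T,T];H^\sigma(\T))$ for all $T>0$ and $\sigma<-1/2$. Up to null sets, the limit $u(t)=\Phi_t\xi$ does not depend on $\rho$.
\item (Invariance) Each $\Phi_t$ preserves $\mu$. For all $t,t'$, we have $\Phi_{t+t'}=\Phi_t\circ\Phi_{t'}$ almost surely.
\item (Stability) For each $T$, there are $\alpha,C>0$ with the following property. If $\xi$ and $\xi'$ have law $\mu$ and are coupled in any way, then $\|\Phi_t\xi-\Phi_t\xi'\|_*\le C\|\xi-\xi'\|_*^\alpha$ for $|t|\le T$.
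\item (Equation) Let $S(t):=e^{-tA\partial_x}$. For each $t$,
\[
u(t)=S(t)\xi+\int_0^tS(t-s)Ju(s)\,ds+\lim_{N\to\infty}\int_0^tS(t-s)B\big(P_Nu(s),P_Nu(s)\big)\,ds,
\]
where each Fourier coefficient converges in $L^1(\mu)$.
\end{enumerate}
\end{theorem}

Our second theorem characterizes $\Phi_t$ by its behavior on short time intervals, in the spirit of Davie's approach to rough differential equations \cite{Dav08}. Let $u_n^N(h;\xi)$ be the term of order $n$ in the Picard series of \eqref{HN} at time $h$, where each $B$ counts once and each $J$ counts twice (see Section \ref{sec:trees}).

\begin{theorem}[Uniqueness]\label{thm:unique}
For all $n\ge0$ and all sufficiently small $h>0$, the limit $u_n(h;\xi):=\lim_Nu_n^N(h;\xi)$ exists in $\|\cdot\|_*$ and does not depend on $\rho$. For every $m\ge1$, the solution from Theorem \ref{thm:main} satisfies
\begin{equation}\label{davie}
\sup_t\Big\|u(t+h)-\sum_{n=0}^mu_n\big(h;u(t)\big)\Big\|_*=O(h^{m/2})\qquad\text{as }h\downarrow0 .
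\end{equation}
Conversely, let $(u(t))_{0\le t\le T}$ be any stochastic process such that each $u(t)$ has law $\mu$ and \eqref{davie} holds for $m=200$. Then $u(t)=\Phi_tu(0)$ almost surely for each $t\in[0,T]$.
\end{theorem}

By scaling, both theorems hold on circles of any length. We can also pass to infinite volume.

\begin{corollary}[The real line]\label{cor:line}
Let $\xi$ be a white noise on $\R$. For dyadic $R$, let $u^{(R)}$ be the $2\pi R$-periodic solution whose data agrees with $\xi$ on $(-\pi R,\pi R)$. Almost surely, the restriction of $u^{(R)}$ to any bounded open subset of $\R^{1+1}$ is eventually independent of $R$. The limit defines a flow which preserves white noise on $\R$.
\end{corollary}

Since the problem is critical, we do not attempt a contraction argument on a time interval independent of $N$. The proof has two parts instead.

\subsubsection{The linearized flow}
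We show that $D\Phi^N_t$ has norm $O(N^{C|t|})$ on $H^{-1/2}$, up to logarithms. To this end, we expand the solution to order $\log N$ on an interval of length $c/\log N$ and then iterate using the invariance of $\mu$. If the feet of the characteristics are used as integration variables, each term of the expansion becomes a multiple integral of $\xi$ against an operator-valued kernel. This kernel is only an affine change of variables followed by multiplication with the indicator function of an interval.

There is no room in the regularity $-1/2$. Low$\times$high-interactions prevent us from raising it, and high$\times$high$\to$low-interactions prevent us from lowering it. At this endpoint, multiplication by an indicator function loses a factor $\log N$. Losing this factor in each of the $\log N$ time steps would ruin the estimate. In Lemma \ref{lem:operators}, we show that the loss is only incurred by a small proportion of the pairings in Wick's formula.

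\subsubsection{Comparison of truncations}
The difference of two truncated solutions need not be small in $H^{-1/2}$, so the bound on the linearized flow cannot be applied to it directly. We compare the associated unitary groups on $L^2(\mu)$ instead. After a Gaussian integration by parts, the difference of their generators is tested against two gradients, each of which is controlled in $H^{1/2}$. Together with one normal form transformation, this gains a fixed power of $N$. For small $t$, the gain beats the loss $N^{C|t|}$.

\subsubsection{Further remarks}
\begin{enumerate}[label=(\roman*),leftmargin=9mm]
\item No renormalization is needed, and we make no assumption on the multiplicities or the arithmetic properties of the speeds. The null condition is necessary for the first Picard iterate to exist. Indeed, if $c_j=c_l$ and $k=0$, the truncated version of \eqref{firstiterate} has variance of order $t^2N$.
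\item In example (b), our results concern the intrinsic variables $(V,\Gamma)$. For wave maps, they do not give the detailed description of the solution obtained in \cite{Bri23}.
\item Several ingredients have earlier sources. The change to characteristic coordinates goes back to \cite{Tar81}. Expansions of logarithmic order are used by Deng and Hani \cite{DH23}, and moment bounds for random operators are central to \cite{Bou96,DNY22}. The balance between a power gain and a loss $N^{C|t|}$ is that of Yudovich \cite{Yud63}. Flows on Gaussian spaces are studied through the Liouville equation in \cite{AF09}, and normal forms were introduced in this area by Shatah \cite{Sha85}. The parity cancellation in Sections \ref{sec:comparison} and \ref{sec:equation} is of the same type as in the high$\times$high$\to$low-estimate of \cite{BLS21}.
\end{enumerate}

\subsection{Open problem: Regularized data}

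Theorem \ref{thm:main} regularizes the equation and keeps the data. We do not know whether the exact solutions of \eqref{H} with data $P_N\xi$ converge to the same limit. Their law is not stationary, and stationarity is what allows us to go beyond times of order $1/\log N$. We also do not know whether condition \eqref{davie} in the uniqueness statement can be replaced by the equation in Theorem \ref{thm:main}.(iv).

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Preparations}

\subsection{Notation and parameters}

We write $\widehat f(k)$ for the Fourier coefficients in the basis $(2\pi)^{-1/2}e^{ikx}$, so that $\E\,\widehat\xi_i(k)\widehat\xi_j(k')=1_{i=j}1_{k+k'=0}$. After an orthogonal change of variables, $A=\operatorname{diag}(c_1,\dots,c_d)$. We set $c_*:=\max_i|c_i|$ and write $B(f,g)_i=\sum_{j,l}B_{ijl}f_jg_l$. Our assumptions read
\begin{equation}\label{Bsym}
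B_{ijl}=B_{ilj},\qquad B_{ijl}+B_{jli}+B_{lij}=0,\qquad B_{ijl}=0\ \text{ if }c_j=c_l .
\end{equation}
They imply
\begin{equation}\label{Banti}
B_{ijl}=-B_{jil}\ \text{ if }c_i=c_j,\qquad\text{and in particular}\qquad B_{iil}=0 .
\end{equation}

We fix $r\ge2$ and only consider cutoffs which equal one on $[-1/r,1/r]$, are supported in $[-r,r]$, and satisfy $\|\rho\|_{C^2}\le r$. This class is convex, and it contains any given finite set of cutoffs if $r$ is large. The convolution kernels of the operators $P_N$ are uniformly bounded in $L^1(\R)$. Constants may depend on $r$, on $A$, and on upper bounds for $|B|$ and $|J|$. We may always assume that $N$ is large.

Let $E_N$ be the space of $\R^d$-valued trigonometric polynomials of degree at most $rN$, with the $L^2$ inner product. The flow $\Phi^N_t$ acts separately on $E_N$ and on its orthogonal complement. On the complement, it is a unitary Fourier multiplier which does not depend on $\rho$. On $E_N$, its vector field is tangent to spheres by \eqref{Bsym} and divergence-free by \eqref{Banti}. Hence $\Phi^N_t$ is global and preserves $\mu$.

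\subsection{Function spaces}

For a weight $w$ and a function $f$ on $\R$, let $\|f\|_w^2:=\int w|\widehat f\,|^2\,d\zeta$. We denote by $X_\pm$ the Hilbert spaces corresponding to
\[
w_\pm(\zeta):=\langle\zeta\rangle\langle\zeta/N\rangle^{\pm1}.
\]
Then $X_+\subseteq H^{1/2}\subseteq X_-$, and the three weights are comparable for $|\zeta|\le rN$.

\begin{lemma}[Localization]\label{lem:loc}
Let $w\in\{w_+,1/w_-\}$ and $\chi\in C_c^\infty(\R)$. If $g=\sum_\zeta g_\zeta e^{i\zeta x}$ is a trigonometric polynomial with period $Q\in\mathbb N$, then
\[
\sum_{a=0}^{Q-1}\|\chi(\cdot-a)g\|_w^2\lesssim_\chi Q\sum_\zeta w(\zeta)|g_\zeta|^2 .
\]
\end{lemma}

\begin{proof}
Since $w(\zeta+\zeta')\lesssim\langle\zeta'\rangle^2w(\zeta)$, multiplication by $\chi$ is bounded in $\|\cdot\|_w$. Choose $\widetilde\chi\in C_c^\infty$ such that $\widetilde\chi(\cdot-a')=1$ on the support of $\chi$ for all $a'\in[0,1]$. By Parseval's identity in $a'$, the left-hand side is at most a constant times
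\[
\int_0^Q\|\widetilde\chi(\cdot-a')g\|_w^2\,da'
=Q\sum_\zeta|g_\zeta|^2\int w(\zeta+\zeta')\,|\widehat{\widetilde\chi}(\zeta')|^2\,d\zeta' .\qedhere
\]
\end{proof}

The next lemma isolates the unbounded part of multiplication by a jump. Let $\hh:=1_{[0,\infty)}\chi_0$, where $\chi_0\in C_c^\infty(\R)$ is fixed, and let $(\Delta_K)_{K=1,2,4,\dots}$ be a smooth Littlewood--Paley decomposition. For $x\in\R$, we define $a_K(x)\in X_+$ and $b_K(x)\in X_-$ by
\[
\langle\psi,a_K(x)\rangle_{X_+}=(\Delta_K\psi)(x),\qquad b_K(x)=(\Delta_K\hh)(\cdot-x).
\]

\begin{lemma}[Multiplication by a jump]\label{lem:jump}
There are operators $R_x$ with $\|R_x\|_{X_+\to X_-}\lesssim1$ such that
\begin{equation}\label{jump}
\hh(\cdot-x)\psi=R_x\psi+\sum_{K'\le K}\langle\psi,a_{K'}(x)\rangle\,b_K(x).
\end{equation}
Furthermore, $\|a_K(x)\|^2+\|b_K(x)\|^2\lesssim\min(1,N/K)$ and
\begin{equation}\label{gram}
\sum_{K,K'}\Big(|\langle a_K(x),a_{K'}(x')\rangle|+|\langle b_K(x),b_{K'}(x')\rangle|\Big)\lesssim\Gc(x-x'),
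\end{equation}
where $\Gc(x):=1+\log_+\min(N,|x|^{-1})$.
\end{lemma}

\begin{proof}
For \eqref{jump}, we may take $x=0$. Then $R_0\psi=\sum_K(F_K+F_K')$, where
\[
F_K:=\Delta_K\hh\sum_{K'\le K}\big(\Delta_{K'}\psi-\Delta_{K'}\psi(0)\big),
\qquad
F_K':=\Delta_K\psi\sum_{K'<K}\Delta_{K'}\hh .
\]
Let $\alpha_K:=K^{1/2}\|\Delta_K\psi\|_{L^2}$. By Bernstein's inequality, $\|\partial_x\Delta_K\psi\|_{L^\infty}\lesssim K\alpha_K$. Since $\widehat\hh$ is a symbol of order $-1$, we have $\|x\Delta_K\hh\|_{L^2}\lesssim K^{-3/2}$. Since $\hh$ is also bounded, it follows that
\[
K^{1/2}\big(\|F_K\|_{L^2}+\|F'_K\|_{L^2}\big)\lesssim\sum_{K'\le K}\frac{K'}{K}\,\alpha_{K'} .
\]
Both $F_K$ and $F_K'$ have frequencies $\lesssim K$. Thus Schur's test gives $\|R_0\psi\|_{H^{1/2}}\lesssim\|\alpha\|_{\ell^2}\lesssim\|\psi\|_{H^{1/2}}$.

The inner products in \eqref{gram} vanish unless $K\sim K'$. In that case, they are Fourier transforms, evaluated at $\pm(x-x')$, of smooth dyadic pieces of $1/w_+$ or $|\widehat\hh|^2w_-$. For $j=0,1$, the $j$-th derivative of either function is $O(\langle\zeta\rangle^{-1-j}\langle\zeta/N\rangle^{-1})$. After at most one integration by parts, the inner products are therefore bounded by a constant times $\min(1,N/K)\min(1,(K|x-x'|)^{-1})$. This gives the remaining claims.
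\end{proof}

\subsection{Gaussian estimates}

We use the Gaussian Poincar\'e inequality, hypercontractivity, and Mehler's formula, for which we refer to \cite{Nua06}. We also use the following case of Finner's inequality \cite{Fin92}. Suppose that $g_1,\dots,g_p\ge0$ are functions of independent random variables and that each variable enters at most four of them. Then $\E\prod_\nu g_\nu\le\prod_\nu\|g_\nu\|_{L^4}$.

Let $\one:=(1,\dots,1)$. We say that a measurable function $e\colon\R^m\to\R$ has \emph{slope} $\beta$ if $e(y+s\one)=e(y)+\beta s$ for all $y$ and $s$.

\begin{lemma}[Random operators]\label{lem:operators}
Let $I$ be an interval of length $\ell\sim1$. Let $\eta_1,\dots,\eta_m$ be continuous, centered, jointly Gaussian processes on $\R$ such that $|\E\,\eta_j(y)\eta_{j'}(y')|\le \Psi_{jj'}(y-y')$ and $\int_{-\ell}^\ell \Psi_{jj'}\lesssim1$. Consider
\[
T:=\int_{I^m}M(y)\prod_{j=1}^m\eta_j(y_j)\,dy,
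\]
where the deterministic kernel $M$ satisfies one of the following conditions:
\begin{enumerate}[label=(\roman*),leftmargin=9mm]
\item $M(y)$ is an operator of norm at most one between two fixed Hilbert spaces, the first of which has dimension $\lesssim N$.
\item $M(y)=\sum_{K,K'}\theta_{K,K'}(y)\,\langle\,\cdot\,,a_{K'}(e(y))\rangle\,b_K(e'(y))$, where $|\theta_{K,K'}|\le1$ and the functions $e,e'$ have slopes of modulus at least $C^{-m}$.
\end{enumerate}
Then $\E\|T\|^p\le N(Cmp)^{mp/2}$ for all even $p\ge4$.
\end{lemma}

\begin{proof}
We use $\|T\|^p\le\operatorname{tr}(T^*T)^{p/2}$. The trace contains $p$ copies of the integral, with variables $y^\nu\in I^m$ indexed by $\nu\in\mathbb Z/p\mathbb Z$. By Wick's formula, its expectation is a sum over the pairings of the $mp$ variables. There are at most $(mp)^{mp/2}$ pairings. In case (i), each of them contributes at most $NC^{mp}$, which proves the claim.

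In case (ii), the trace of the product of the $p$ kernels is a sum of products of inner products, with one inner product for each junction $(\nu,\nu+1)$. By \eqref{gram}, its modulus is at most
\[
C^p\prod_\nu g_\nu,\qquad g_\nu:=\Gc\big(e_\nu(y^\nu)-e_\nu(y^{\nu+1})\big),
\]
where $e_\nu$ alternates between $e$ and $e'$. Fix a pairing. In each pair, we keep one variable and freeze the difference of the two. The frozen differences are integrated against the functions $\Psi_{jj'}$ at the end, which costs $C^{mp}$. At the same cost, we regard the remaining variables as independent and uniformly distributed on $I$. Each of them enters at most two copies, and hence at most four of the $g_\nu$. By Finner's inequality, it suffices to estimate $\|g_\nu\|_{L^4}$.

We call a junction \emph{linked} if some variable of $y^\nu$ is paired with some variable of $y^{\nu+1}$. For a linked junction, we use $g_\nu\le1+\log N$. For an unlinked junction, $y^\nu$ and $y^{\nu+1}$ are independent. Moreover, shifting all random variables which enter $y^\nu$ by $s$ shifts $y^\nu$ by $s\one$. We apply Fubini's theorem along lines in this direction and use the bound on the slope. This shows that $e_\nu(y^\nu)$ has a density bounded by $C^m$. Hence $\|g_\nu\|_{L^4}\lesssim m$.

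Thus the pairing contributes at most $C^{mp}\sum_{S}(\log N)^{|S|}$, where $S$ runs over all subsets of its linked junctions. Since $p\ge4$, different junctions must be linked by different pairs. The number of pairings which link all junctions in a given set $S$ is therefore at most $m^{2|S|}(mp)^{mp/2-|S|}$. In total,
\[
\E\|T\|^p\le(Cmp)^{mp/2}\Big(1+\frac{m\log N}{p}\Big)^p\le(Cmp)^{mp/2}\,m^pN .
\]
Since $m^p\le2^{mp}$, this proves the claim.
\end{proof}

We call a function on $E_N$ \emph{admissible} if it is smooth and it and each of its derivatives grow at most exponentially. Since $\Phi^N_t$ preserves $\|\xi\|_{L^2}$, Gronwall's inequality shows that this class is preserved by composition with $\Phi^N_t$. We write
\[
[G]:=\big(\E\|\nabla G\|_{H^{1/2}}^4\big)^{1/4},
\]
where $\nabla$ is the gradient in $\xi\in E_N$. A polynomial vector field $V$ on $E_N$ is called \emph{incompressible} if $\operatorname{div}V=\langle\xi,V\rangle$. Equivalently, $V\cdot\nabla$ is antisymmetric in $L^2(\mu)$. The next lemma is an instance of the Hodge decomposition on Gaussian space \cite{Shi86}.

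\begin{lemma}[Integration by parts]\label{lem:ibp}
If $V$ is incompressible and $G,H$ are admissible, then
\[
\big|\E[H\,V\cdot\nabla G]\big|\le\big(\E\|DV\|^2_{H^{1/2}\to H^{-1/2}}\big)^{1/2}\,[G]\,[H].
\]
\end{lemma}

\begin{proof}
In orthonormal coordinates, let $\partial_a^*:=\xi_a-\partial_a$ and $\Nc:=\sum_a\partial_a^*\partial_a$. Set $Y_a:=(\Nc+1)^{-1}V_a$. Then $\sum_a\partial_a^*Y_a$ has mean zero and $\Nc\sum_a\partial_a^*Y_a=\sum_a\partial_a^*V_a=0$. Hence $\sum_a\partial^*_aY_a=0$. Using $[\partial_a,\partial_b^*]=\delta_{ab}$, we obtain
\[
\sum_b\partial_b^*(\partial_bY_a-\partial_aY_b)=(\Nc+1)Y_a=V_a .
\]
We insert this identity and integrate by parts. The second derivatives of $G$ cancel by antisymmetry, which leaves
\[
\E[H\,V\cdot\nabla G]=\sum_{a,b}\E\big[(\partial_bY_a-\partial_aY_b)\,\partial_bH\,\partial_aG\big].
\]
Finally, $DY=\int_0^\infty e^{-2s}e^{-s\Nc}DV\,ds$. By Mehler's formula, $e^{-s\Nc}$ is a contraction on $L^2(\mu)$ with values in any normed space. The claim follows from H\"older's inequality.
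\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The Picard expansion}

\subsection{Trees}\label{sec:trees}

Let $v(t):=S(-t)u^N(t)$. Then $\partial_tv=J_tv+B_t(v,v)$, where
\begin{equation}\label{interaction}
\begin{aligned}
(J_tf)_i&=\sum_jJ_{ij}\,f_j\big(\cdot+(c_i-c_j)t\big),\\
B_t(f,g)_i&=\sum_{j,l}B_{ijl}\,P_N\Big[(P_Nf_j)\big(\cdot+(c_i-c_j)t\big)\,(P_Ng_l)\big(\cdot+(c_i-c_l)t\big)\Big].
\end{aligned}
\end{equation}
We define $v_{-1}:=0$, $v_0:=\xi$, and
\begin{equation}\label{picard}
v_n(t):=\int_0^t\Big(J_sv_{n-2}(s)+\sum_{n_1+n_2=n-1}B_s\big(v_{n_1}(s),v_{n_2}(s)\big)\Big)\,ds\qquad(n\ge1).
\end{equation}
The Picard terms in Theorem \ref{thm:unique} are $u_n^N(t;\xi):=S(t)v_n(t)$. Unless stated otherwise, we restrict to $\xi\in E_N$ until the end of Section \ref{sec:comparison}.

By iterating \eqref{picard}, we write $v_n$ as a sum of at most $C^n$ \emph{trees}. A tree has $m$ binary vertices, which stand for $B_s$, and $m'$ unary vertices, which stand for $J_s$. Its \emph{order} is $n=m+2m'$. Each edge carries a component $i$, and hence a speed $c_i$. Each of the $m+1$ leaves carries a component of $\xi$. The time variables of the vertices are ordered along the tree. By \eqref{Bsym}, we may assume that the two inputs of each binary vertex have different speeds.

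A \emph{marked tree} is the linear operator on $E_N$ obtained by replacing $\xi$ at one leaf with an arbitrary $f\in E_N$. The derivative $W_n:=D_\xi v_n$ is a sum of at most $C^n$ marked trees.

\subsection{The operator estimate}

From now on, $\delta\in(0,1]$ denotes a number with $2\pi/\delta\in\mathbb N$. We use the norm
\[
\|f\|_\delta^2:=\sum_k\langle\delta k\rangle^{-1}|\widehat f(k)|^2,
\]
and we use the same symbol for the operator norm on $E_N$.

\begin{proposition}[Marked trees]\label{prop:tree}
Let $T$ be a marked tree of order $n\ge1$ at a time $|t|\le\delta$. For all even $p\ge4$,
\begin{equation}\label{treebound}
\E\|T\|_\delta^p\le\frac N\delta\,(C\delta np)^{np/2}.
\end{equation}
The same holds if some of the operators $P_N$ in the tree are replaced by $P_{N'}$ with $N'\le N$.
\end{proposition}

\begin{proof}
We only use that the operators $P_{N'}$ have kernels bounded in $L^1$ and map into $E_N$, so the last statement needs no separate proof. By symmetry, let $t\ge0$. If $m=0$, then $T$ is an integral of translations and $\|T\|_\delta\le(C\delta)^{n/2}$. We now assume that $m\ge1$. We number the leaves $0,\dots,m$, where leaf $0$ is the marked one.

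\medskip
\emph{Step 1: Reductions.}
Since $P_N$ commutes with $J_s$, each leaf can be combined with the operator $P_N$ at the input of the nearest binary vertex. We write all other operators $P_N$ as integrals of translations and move these translations to the leaves. We then freeze the translations and the times of the unary vertices. By Minkowski's inequality, this costs a factor $C^n\delta^{m'}$. It remains to estimate
\begin{equation}\label{frozen}
T'f(x)=\int_\Sigma F\big(x+\ell_0(s)\big)\prod_{j=1}^m\eta_j\big(x+\ell_j(s)\big)\,ds,
\end{equation}
tested against trigonometric polynomials $\varphi$ of degree at most $rN$. Here $F$ is a translate of a component of $P_Nf$, and each $\eta_j$ is a translate of a component of $P_N\xi$. The vector $s$ consists of the times of the binary vertices, and $\Sigma\subseteq[0,\delta]^m$ is compact and convex.

The affine functions $\ell_j$ can be read off from \eqref{interaction}. We assign the position $x$ to the root. Passing through a vertex with time $s_0$, from an output of speed $c$ to an input of speed $c'$, adds $(c-c')s_0$ to the position. The position of leaf $j$ is $x+\ell_j(s)$. Since the times decrease along each path, summation by parts gives $|\ell_j|\le2c_*\delta$ on $\Sigma$.

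We now measure $x$ and $s$ in units of $\delta$ and replace $\eta_j(y)$ by $\delta^{1/2}\eta_j(\delta y)$. This produces a factor $\delta^{m/2}$ in front of \eqref{frozen}. All functions now have period $Q:=2\pi/\delta$ and frequencies $|\zeta|\le rN$, and the weight $\langle\delta k\rangle$ becomes $\langle\zeta\rangle$. Moreover, $|\ell_j|\le2c_*$ on $\Sigma$, and the $\eta_j$ satisfy the assumptions of Lemma \ref{lem:operators}. Since $\delta^{m'}\delta^{m/2}=\delta^{n/2}$, it suffices to show that the norm of the rescaled bilinear form on $H^{-1/2}\times H^{1/2}$ has $p$-th moment at most $QN(Cmp)^{mp/2}$.

\medskip
\emph{Step 2: Characteristic coordinates.}
Consider a binary vertex with time $s_0$, output position $x$, and output speed $c$. Let $x',x''$ be the positions of its inputs and $c'\ne c''$ their speeds. Then
\[
s_0=\frac{x'-x''}{c''-c'},\qquad x=\frac{(c''-c)x'+(c-c')x''}{c''-c'} .
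\]
By induction over the tree, the map $(x,s)\mapsto(y_0,y):=(x+\ell_j(s))_{j=0}^m$ is an affine bijection of $\R^{m+1}$ with Jacobian at least $C^{-m}$. Its inverse satisfies
\[
x=\omega_0y_0+\omega\cdot y+\omega_*,\qquad\omega_0+\omega\cdot\one=1 .
\]
The coefficient $\omega_0$ is a product of at most $m$ ratios of differences of speeds. Hence either $\omega_0=0$ or $C^{-m}\le|\omega_0|\le C^m$.

The image $\mathcal D$ of $\R\times\Sigma$ is convex and invariant under translations in the direction $\one$. Each nonempty fiber $\mathcal D_y:=\{y_0\colon(y_0,y)\in \mathcal D\}$ is therefore an interval $[e_1(y),e_2(y)]$. If $\mathcal D_y$ is empty, we set $e_1(y)=e_2(y):=y_1$. Then $e_1$ and $e_2$ have slope one.

\medskip
\emph{Step 3: Localization.}
Choose $\chi\in C_c^\infty((-1,1))$ with $\sum_{a\in\mathbb Z}\chi(\cdot-a)=1$, and let $\varphi_a:=\chi(\cdot-a)\varphi$. If $x$ lies in the support of $\varphi_a$, then $y_0,\dots,y_m$ lie in $I_a:=[a-1-2c_*,a+1+2c_*]$. Choose $\widetilde\chi\in C_c^\infty$ equal to one on $I_0$, and let $\hh$ agree with $1_{[0,\infty)}$ on a sufficiently large fixed interval. Up to the inverse of the Jacobian, $\int_0^Q(T'f)\varphi\,dx$ equals
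\[
\sum_{a=0}^{Q-1}\int_\R\widetilde\chi(y_0-a)F(y_0)\,\big(T_{a,1}\varphi_a-T_{a,2}\varphi_a\big)(y_0)\,dy_0,
\]
where
\[
(T_{a,\iota}\varphi_a)(y_0):=\int_{I_a^m}\hh\big(y_0-e_\iota(y)\big)\,\varphi_a(\omega_0y_0+\omega\cdot y+\omega_*)\prod_{j=1}^m\eta_j(y_j)\,dy .
\]
The functions $\varphi_a$ form a subspace of $X_+$ of dimension $\lesssim N$, and we view $T_{a,\iota}$ as an operator from this subspace to $X_-$. By Cauchy--Schwarz and Lemma \ref{lem:loc}, the norm of our bilinear form is at most $C^m\max_{a,\iota}\|T_{a,\iota}\|$. It remains to prove that
\begin{equation}\label{Tai}
\E\|T_{a,\iota}\|^p\le N(Cmp)^{mp/2}.
\end{equation}

\medskip
\emph{Step 4: Proof of \eqref{Tai}.}
If $\omega_0=0$, the kernel of $T_{a,\iota}$ is
\[
\varphi_a\mapsto\sum_{K,K'}\langle\varphi_a,a_{K'}(\omega\cdot y+\omega_*)\rangle\,b_K(e_\iota(y)).
\]
Both arguments have slope one, and Lemma \ref{lem:operators}.(ii) applies.

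If $\omega_0\neq0$, let $\psi:=\varphi_a(\omega_0\,\cdot\,+\omega_*)$, so that $\|\psi\|_{X_+}\le C^m\|\varphi_a\|_{X_+}$. By \eqref{jump}, the kernel is
\[
\psi\mapsto R_{e_\iota(y)}\big[\psi(\cdot+\omega\cdot y/\omega_0)\big]
+\sum_{K'\le K}\big\langle\psi,a_{K'}\big(e_\iota(y)+\omega\cdot y/\omega_0\big)\big\rangle\,b_K(e_\iota(y)).
\]
The first term is uniformly bounded, and we apply Lemma \ref{lem:operators}.(i). In the second term, the argument of $a_{K'}$ has slope $1/\omega_0$, and we apply Lemma \ref{lem:operators}.(ii). This proves \eqref{Tai}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The linearized flow}

In this section, we allow a coupling constant $\lambda\in(0,1]$ and replace $(B,J)$ by $(\lambda B,\lambda^2J)$. Values $\lambda<1$ are only needed in Section \ref{sec:unique}. A tree of order $n$ is then multiplied by $\lambda^n$. We set $\varepsilon:=\lambda^2\delta$, so that \eqref{treebound} holds with $C\varepsilon np$ in place of $C\delta np$.

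\begin{proposition}[Logarithmic time intervals]\label{prop:local}
There are constants $C_0,c_0>0$ with the following property. Let $L$ be an integer with $100\log(N/\varepsilon)\le L\le c_0/\varepsilon$, and set
\[
\kappa:=C_0(\varepsilon L)^{1/2},\qquad\Lambda:=N^2/\varepsilon .
\]
Outside an event of probability at most $e^{-L}$, we have for all $|t|\le\delta$ and $0\le m\le L$ that
\[
\big\|(D_\xi v(t))^{\pm1}\big\|_\delta\le3,
\qquad
\Big\|v(t)-\sum_{n=0}^mv_n(t)\Big\|_\delta\le2\Lambda\kappa^{m+1}+8e^{-L}.
\]
\end{proposition}

\begin{proof}
We first choose $C_0$ large and then $c_0$ so small that $\kappa\le e^{-2}$. We have $L\le\Lambda\le e^{L/50}$. By Bernstein's inequality, the bilinear operator $B_t$ has norm $\lesssim N^{3/2}$ with respect to $\|\cdot\|_\delta$. Thus $B_t$ and $J_t$ both have norm at most $\Lambda$.

\medskip
\emph{Step 1: The Picard terms.}
We claim that, outside an event of probability at most $e^{-L}$,
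\begin{equation}\label{goodterms}
\|W_n(t)\|_\delta\le\kappa^n,\qquad\|v_n(t)\|_\delta\le\Lambda\kappa^n\qquad(0\le n\le L,\ |t|\le\delta).
\end{equation}
Since $\E\exp(\|\xi\|_{L^2}^2/4)\le e^{CN}$, the bound $\|\xi\|_\delta\le\Lambda$ fails with probability at most $e^{-2L}$. Let $\mathfrak S_n(t)$ be the sum of the norms of all marked trees of order $n$. Then $\|W_n\|_\delta\le\mathfrak S_n$ and $\|v_n\|_\delta\le\mathfrak S_n\|\xi\|_\delta$. For $1\le n\le L$, we apply Proposition \ref{prop:tree} with an even $p\in[4L/n,6L/n]$. If $C_0$ is large, Markov's inequality gives
\[
\mathbb P\big(\mathfrak S_n(t)>\kappa^n/2\big)\le\frac N\delta\,e^{-np}\le\Lambda e^{-4L}.
\]
Take a grid in $[-\delta,\delta]$ with spacing $\varepsilon/(8\Lambda^3)$, which has at most $\Lambda^4$ points. Outside a further event of probability $\Lambda^6e^{-4L}\le e^{-2L}$, the bounds \eqref{goodterms} for $n\ge1$ hold at the grid points with an additional factor $1/2$. As long as \eqref{goodterms} holds, \eqref{picard} gives
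\[
\|\partial_tW_n\|_\delta\le3\Lambda^3\kappa^{n-2},\qquad\|\partial_tv_n\|_\delta\le3\Lambda^4\kappa^{n-2}.
\]
Since $\kappa^2\ge\varepsilon$, a continuity argument proves \eqref{goodterms} between the grid points.

\medskip
\emph{Step 2: The remainder.}
Let $\bar v:=\sum_{n=0}^Lv_n$ and $W:=\sum_{n=0}^LW_n$. By \eqref{goodterms}, $\|W^{\pm1}\|_\delta\le2$. By \eqref{picard},
\[
\partial_t\bar v=J_t\bar v+B_t(\bar v,\bar v)-\mathcal E,
\qquad
\partial_tW=J_tW+2B_t(\bar v,W\,\cdot\,)-\mathcal E',
\]
where $\mathcal E$ and $\mathcal E'$ collect the terms of order greater than $L$. Their norms are at most $\Lambda^6\kappa^{L-1}\le e^{-L}$. We now write $v=\bar v+Wz$ and $D_\xi v=WZ$. Then $z(0)=0$, $Z(0)=\operatorname{Id}$, and
\[
W\partial_tz=\mathcal E+\mathcal E'z+B_t(Wz,Wz),
\qquad
W\partial_tZ=\mathcal E'Z+2B_t(Wz,WZ\,\cdot\,).
\]
Since $\Lambda e^{-L}$ is small and $\delta\le1$, a continuity argument gives $\|z\|_\delta\le4e^{-L}$. It follows that $\|\partial_tZ\|_\delta\lesssim\Lambda e^{-L}\|Z\|_\delta$, and hence $\|Z^{\pm1}\|_\delta\le3/2$. Together with \eqref{goodterms}, this proves both estimates.
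\end{proof}

\begin{corollary}[Growth of the linearized flow]\label{cor:lin}
There is a time $T_0\in(0,1/2]$ such that
\[
\Theta_N:=\sup_{|t|\le T_0}\max_\pm\big\|(D\Phi^N_t)^{\pm1}\big\|_{H^{-1/2}\to H^{-1/2}}
\]
satisfies $\|\Theta_N\|_{L^8(\mu)}\lesssim N^{1/36}$.
\end{corollary}

\begin{proof}
We take $\lambda=1$. For an integer $L\ge200\log N$, choose $\delta\in[c_0/(2L),c_0/L]$. Then Proposition \ref{prop:local} applies. By the invariance of $\mu$, we can use it with the data $\Phi^N_{j\delta}\xi$ for each integer $j$ with $|j|\le T_0/\delta$. The operators $S(t)$ are isometries, and
\[
\|f\|_{H^{-1/2}}\le\|f\|_\delta\le\delta^{-1/2}\|f\|_{H^{-1/2}}.
\]
Hence the chain rule gives
\[
\mathbb P\big(\Theta_N>CL^{1/2}e^{CT_0L}\big)\le CLe^{-L}.
\]
If $T_0$ is small, summing over $L$ yields $\|\Theta_N\|_{L^8}\lesssim(\log N)^{1/2}N^{200CT_0}\lesssim N^{1/36}$.
\end{proof}

\begin{corollary}[Asymptotic expansion]\label{cor:exp}
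Let $0<a<1$, $N^{-1/a}\le\varepsilon\le N^{-a}$, $|t|\le\delta$, and $2\le p<\infty$. Every tree $\Tc$ of order $n\ge1$, including those with mixed cutoffs, satisfies
\begin{equation}\label{variance}
\big\|\widehat\Tc(k)-\E\widehat\Tc(k)\big\|_{L^p(\mu)}\lesssim_{a,n,p}\langle k\rangle^{1/2}(\varepsilon\log N)^{n/2}.
\end{equation}
Furthermore, for every $m\ge0$ and without the restriction to $E_N$,
\begin{equation}\label{expansion}
\Big\|v(t)-\sum_{n=0}^mv_n(t)\Big\|_{L^p(\mu;H^{-2})}\lesssim_{a,m,p}(\varepsilon\log N)^{(m+1)/2}.
\end{equation}
\end{corollary}

\begin{proof}
The gradient of $\langle\Tc,\varphi\rangle$ is the sum of $T^*\varphi$ over all markings $T$ of $\Tc$, and we have $\|T^*\varphi\|_{L^2}\le\|T\|_\delta\|\varphi\|_{H^{1/2}}$. Thus \eqref{variance} follows from Proposition \ref{prop:tree} with a moment of order $\log N$, the Poincar\'e inequality, and hypercontractivity.

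On the complement of $E_N$, the estimate \eqref{expansion} is the usual remainder bound for a linear equation with bounded coefficients. We now work on $E_N$. For every real coupling constant $\lambda$, the solution $v(t)$ has law $\mu$ and hence mean zero. Differentiating at $\lambda=0$ gives $\E v_n=0$. By \eqref{variance}, $v_n$ is therefore $O((\varepsilon\log N)^{n/2})$ in $L^p(\mu;H^{-2})$.

It remains to find $\widetilde m\ge m$ such that the remainder after order $\widetilde m$ is $O(N^{-(m+1)/a})$. We use Proposition \ref{prop:local} with $L=\lceil C_1\log N\rceil$. For large $N$, we have $\kappa\le N^{-a/3}$. If first $\widetilde m$ and then $C_1$ are chosen large, this gives the desired bound outside an event of probability $N^{-C_1}$. On the exceptional event, we use $\|v\|_{L^2}=\|\xi\|_{L^2}$ and $\|v_n\|_{L^2}\lesssim_n(1+N\|\xi\|_{L^2})^{n+1}$. By H\"older's inequality, its contribution is acceptable for large $C_1$.
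\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Comparison of truncations}\label{sec:comparison}

The goal of this section is the following estimate.

\begin{proposition}[Comparison]\label{prop:compare}
Let $\Phi^{0}_t$ and $\Phi^{1}_t$ be the flows of \eqref{HN} for the same $N$ and two cutoffs $\rho_0$ and $\rho_1$. Then
\[
\sup_{|t|\le T_0}\|\Phi^1_t\xi-\Phi^0_t\xi\|_*\lesssim N^{-1/8}.
\]
\end{proposition}

For $0\le\tau\le1$, let $\rho_\tau:=(1-\tau)\rho_0+\tau\rho_1$. We write the corresponding vector field on $E_N$ as
\[
X=X_0+J\xi+\mathcal B,\qquad X_0(\xi):=-A\partial_x\xi,\qquad\mathcal B(\xi):=P_NB(P_N\xi,P_N\xi).
\]
Our convention for the Lie bracket is $[X,Z]=DZ\,X-DX\,Z$.

\subsection{Normal form}

\begin{lemma}[Decomposition of the error]\label{lem:nf}
There are incompressible vector fields $Z$ and $R$ such that $\partial_\tau X=[X,Z]+R$ and, for all admissible $G$ and $H$,
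\begin{equation}\label{small}
\big|\E[H\,Z\cdot\nabla G]\big|+\big|\E[H\,R\cdot\nabla G]\big|\lesssim N^{-1/3}\,[G]\,[H].
\end{equation}
\end{lemma}

\begin{proof}
A \emph{triad} consists of three pairs $(i,k_0),(j,k_1),(l,k_2)$ with $k_0+k_1+k_2=0$. Let $\mm$ be a function of triads which is invariant under permutations and turns into its complex conjugate when all frequencies change sign. We define a vector field $V_\mm$ by
\[
\widehat{V_\mm(\xi)}_i(-k_0):=(2\pi)^{-1/2}\sum_{j,l}\ \sum_{k_1+k_2=-k_0}\mm\,B_{ijl}\,\widehat\xi_j(k_1)\,\widehat\xi_l(k_2).
\]
By \eqref{Bsym} and \eqref{Banti}, $\langle\xi,V_\mm\rangle=\operatorname{div}V_\mm=0$, so $V_\mm$ is incompressible. Moreover,
\begin{equation}\label{homological}
[X_0,V_\mm]=V_{-i\Omega\mm},\qquad\Omega:=c_ik_0+c_jk_1+c_lk_2 .
\end{equation}

We have $\mathcal B=V_{\mathsf b}$ and $\partial_\tau X=V_{\mathsf d}$, where $\mathsf b:=\prod_{a=0}^2\rho_\tau(k_a/N)$ and $\mathsf d:=\partial_\tau\mathsf b$. Both symbols are bounded, even, and Lipschitz with constant $O(1/N)$. The symbol $\mathsf d$ is a sum of three products of bounded functions of one frequency, and it vanishes if $\max_a|k_a|\le N/r$.

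Fix a small constant $\gamma>0$. We call a frequency \emph{low} if its modulus is at most $\gamma N$, and \emph{high} otherwise. A triad in the support of $\mathsf d$ has at most one low frequency. If it has one, then the other two frequencies have modulus at least $N/(2r)$. We decompose $V_{\mathsf d}=V^{(1)}+V^{(2)}+V^{(3)}$ according to the following three cases.

\medskip
\emph{Case 1: All frequencies are high.}
Then $\langle DV^{(1)}f,g\rangle$ is a finite linear combination of integrals $\int(M_0g_i)(M_1f_j)(M_2\xi_l)\,dx$. Here the $M_a$ are bounded Fourier multipliers, and $M_0,M_1$ are supported on high frequencies. Each integral is bounded by a constant times
\begin{equation}\label{twohigh}
N^{-1}\|M_2\xi\|_{L^\infty}\|f\|_{H^{1/2}}\|g\|_{H^{1/2}}.
\end{equation}
By Bernstein's inequality, $\|M_2\xi\|_{L^2(\mu;L^\infty)}\lesssim N^{1/6}\|M_2\xi\|_{L^6(\mu;L^6)}\lesssim N^{2/3}$. By Lemma \ref{lem:ibp}, $V^{(1)}$ satisfies the bound in \eqref{small}.

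\medskip
\emph{Case 2: One frequency is low, and the two high waves have the same speed.}
By the null condition, the output cannot be the low frequency. Hence $V^{(2)}(\xi)=\Xi(\xi)\xi$, where the operator $\Xi(\xi)$ depends only on the low modes of $\xi$ and maps high modes to high modes. It is antisymmetric by \eqref{Banti}. Integrating by parts in the high modes gives
\[
\E[H\,V^{(2)}\cdot\nabla G]=\E\langle\Xi(\xi)\nabla H,\nabla G\rangle .
\]
The bilinear form $\langle\Xi(\xi)f,g\rangle$ is again bounded by terms of the form \eqref{twohigh}. Thus $V^{(2)}$ satisfies the bound in \eqref{small}.

\medskip
\emph{Case 3: One frequency is low, and the two high waves have different speeds.}
Let $\mathsf d_3$ be the restriction of $\mathsf d$ to these triads. If $\gamma$ is small, then $|\Omega|\gtrsim N$ on its support. We set $Z:=V_{i\mathsf d_3/\Omega}$. By \eqref{homological}, $V^{(3)}=[X_0,Z]$. The desired identity therefore holds with
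\[
R:=V^{(1)}+V^{(2)}-[J\xi,Z]-[\mathcal B,Z].
\]
The bracket of two incompressible fields is incompressible. By Lemma \ref{lem:ibp}, it remains to estimate the derivatives of $Z$, $[J\xi,Z]$, and $[\mathcal B,Z]$.

For a random operator $M$ on $E_N$ with matrix entries $M(k,k')$ in the Fourier basis, comparison with the Hilbert--Schmidt norm gives
\begin{equation}\label{HS}
\E\|M\|^2_{H^{1/2}\to H^{-1/2}}\le\sum_{k,k'}\frac{\E|M(k,k')|^2}{\langle k\rangle\langle k'\rangle}\lesssim(\log N)^2\max_{k,k'}\E|M(k,k')|^2 .
\end{equation}
The fields $Z$ and $[J\xi,Z]$ are quadratic with coefficients $O(1/N)$. The entries of their derivatives are thus $O(1/N)$ in $L^2(\mu)$, which is acceptable. Each entry of $D[\mathcal B,Z]$ is a sum of $O(N)$ monomials $\widehat\xi_j(q)\widehat\xi_l(k-k'-q)$ with coefficients $O(1/N)$, so its variance is $O(1/N)$. By \eqref{HS}, the contribution of $D[\mathcal B,Z]-\E D[\mathcal B,Z]$ is $O(N^{-1/2}\log N)$.

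The mean $\E D[\mathcal B,Z]$ is a Fourier multiplier with a bounded matrix symbol $\mathcal M(k)$. We claim that
\begin{equation}\label{parity}
|\mathcal M(k)|\lesssim|k|/N .
\end{equation}
This bounds its norm from $H^{1/2}$ to $H^{-1/2}$ by $O(1/N)$ and completes the proof. In proving \eqref{parity}, we may assume that $k$ is low. Since $\mathcal B$ and $Z$ only multiply different components of $\xi$, both have mean zero. Hence $\E D[\mathcal B,Z]=\E[DZ\,D\mathcal B-D\mathcal B\,DZ]$. It follows that each entry of $\mathcal M(k)$ is a fixed linear combination of sums
\[
\sum_q\frac{(\mathsf b\mathsf d)(k,q,-k-q)}{(c_j-c_l)q+(c_i-c_l)k},\qquad c_j\neq c_l .
\]
Only frequencies $|q|\sim N$ contribute. Replacing $k$ by $0$ changes each summand by $O(|k|/N^2)$. For $k=0$, the summand is odd in $q$, and the sum vanishes. This proves \eqref{parity}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:compare}}

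Let $U^\tau_tG:=G\circ\Phi^\tau_t$, where $\Phi^\tau_t$ is the flow for the cutoff $\rho_\tau$. This is a unitary group on $L^2(\mu)$ with generator $X\cdot\nabla$. Fix $|t|\le T_0$ and $\varphi\in E_N$. We set $G(\xi):=\langle\xi,\varphi\rangle$ and $H:=U^0_tG$. By unitarity and Duhamel's formula,
\begin{equation}\label{duhamel}
\begin{aligned}
\|U_t^1G-U_t^0G\|_{L^2(\mu)}^2&=-2\,\E\big[H\,(U^1_tG-U^0_tG)\big]\\
&=-2\int_0^1\!\!\int_0^t\E\big[H_s\,\partial_\tau X\cdot\nabla G_s\big]\,ds\,d\tau,
\end{aligned}
\end{equation}
where $G_s:=U^\tau_sG$ and $H_s:=U^\tau_{s-t}H$. Since $X\cdot\nabla$ is antisymmetric,
\[
\E\big[H_s\,[X,Z]\cdot\nabla G_s\big]=-\frac{d}{ds}\E\big[H_s\,Z\cdot\nabla G_s\big].
\]
By Lemma \ref{lem:nf}, the expression \eqref{duhamel} is therefore bounded by $CN^{-1/3}\sup_{s,\tau}[G_s][H_s]$.

The norm of $(D\Phi^\tau_s)^*$ on $H^{1/2}$ equals the norm of $D\Phi^\tau_s$ on $H^{-1/2}$. Using the chain rule, the invariance of $\mu$, H\"older's inequality, and Corollary \ref{cor:lin}, we obtain
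\[
[G_s]\lesssim N^{1/36}\|\varphi\|_{H^{1/2}},\qquad[H_s]\lesssim N^{2/36}\|\varphi\|_{H^{1/2}}.
\]
Hence $\E\langle\Phi^1_t\xi-\Phi^0_t\xi,\varphi\rangle^2\lesssim N^{-1/4}\|\varphi\|^2_{H^{1/2}}$. We sum this estimate over the real Fourier basis with weights $\langle k\rangle^{-4}$. Since the two flows agree on the complement of $E_N$, the proposition follows. \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Global well-posedness}

\subsection{Convergence, invariance, and stability}

We apply Proposition \ref{prop:compare} with $\rho_0=\rho$ and $\rho_1=\rho(\cdot/2)$, and sum over dyadic scales. This yields maps $\Phi_t$ with
\begin{equation}\label{rate}
\|\Phi^N_t\xi-\Phi_t\xi\|_*\lesssim N^{-1/8}\qquad(|t|\le T_0).
\end{equation}
As limits of measure-preserving maps, they preserve $\mu$. By Proposition \ref{prop:compare}, they do not depend on the cutoff.

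\begin{lemma}[Stability]\label{lem:stable}
If $\xi$ and $\xi'$ both have law $\mu$ and $|t|\le T_0$, then
\[
\|\Phi_t\xi-\Phi_t\xi'\|_*\lesssim\|\xi-\xi'\|_*^{1/96}.
\]
\end{lemma}

\begin{proof}
We may assume that $\epsilon:=\|\xi-\xi'\|_*$ is small and positive. Choose a dyadic $N\sim\epsilon^{-1/12}$, let $\Pi$ be the orthogonal projection onto $E_N$, and set $w(t):=\Pi(\Phi^N_t\xi'-\Phi^N_t\xi)$. By \eqref{rate} and $\|(1-\Pi)\xi\|_*\lesssim N^{-3/2}$, it suffices to show that $\|w(t)\|_*\lesssim N^{-1/8}$.

The function $w$ solves the equation linearized along $\Phi^N_t\xi$ with the source term $\mathcal B(w)$. Writing $w=D\Phi^N_t(\xi)z$, we obtain
\[
\|\partial_tz\|_{H^{-1/2}}\lesssim\Theta_N(\xi)^3N^{3/2}\|z\|^2_{H^{-1/2}}.
\]
If $\Theta_N(\xi)\le N$ and $\|w(0)\|_{H^{-1/2}}\le N^{-10}$, a continuity argument gives $\|w(t)\|_{H^{-1/2}}\le2N^{-9}$. By Corollary \ref{cor:lin} and Markov's inequality, these two conditions fail with probability $\lesssim N^{-1}+N^{23}\epsilon^2\lesssim N^{-1}$. Since $w(t)$ has a bounded fourth moment in $H^{-2}$, this event contributes $O(N^{-1/4})$.
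\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}.(i)--(iii)]
\emph{Step 1: Fixed times.}
Suppose that $\|\Phi^N_t\xi-\Phi_t\xi\|_*\lesssim N^{-\theta}$ for some $t$ and $\theta>0$. For $|s|\le T_0$, the invariance of $\mu$, \eqref{rate}, and Lemma \ref{lem:stable} give
\begin{align*}
\|\Phi^N_{t+s}\xi-\Phi_s\Phi_t\xi\|_*
&\le\|(\Phi^N_s-\Phi_s)(\Phi^N_t\xi)\|_*+\|\Phi_s\Phi^N_t\xi-\Phi_s\Phi_t\xi\|_*\\
&\lesssim N^{-1/8}+N^{-\theta/96}.
\end{align*}
By induction, the limit $\Phi_t$ exists for all $t$. For each $T$, there is a $\theta=\theta(T)>0$ such that
\begin{equation}\label{globalrate}
\sup_{|t|\le T}\|\Phi^N_t\xi-\Phi_t\xi\|_*\lesssim_TN^{-\theta}.
\end{equation}
We also obtain $\Phi_{t+s}=\Phi_s\circ\Phi_t$ for $|s|\le T_0$, and hence for all $s$. This proves (ii) and the independence of $\rho$. Iterating Lemma \ref{lem:stable} proves (iii).

\medskip
\emph{Step 2: Uniformity in time.}
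For all $0<a<1/2$, $2\le p<\infty$, and $0<h\le1$, we claim that
\begin{equation}\label{timereg}
\|u^N(t+h)-u^N(t)\|_{L^p(\mu;H^{-2})}\lesssim_{a,p}N^ah^{1/2}.
\end{equation}
By invariance, we may take $t=0$. For $h\ge N^{-a}/2$, the claim is trivial. For $h\le N^{-2}$, it holds since $\partial_tu^N=O(N)$ in $L^p(\mu;H^{-2})$. In the remaining range, we use \eqref{expansion} with $m=0$, $\lambda=1$, and $\delta\in[h,2h]$, together with $(S(h)-1)\xi=O(h)$ in the same norm.

Let $-2<\sigma<\sigma'<-1/2$. We interpolate \eqref{globalrate} and \eqref{timereg} with the uniform bound for $u^N(t)$ in $L^p(\mu;H^{\sigma'})$, and we apply Kolmogorov's continuity theorem. This yields $\beta,\theta'>0$, independent of $a$, such that
\[
\|u^{2N}-u^N\|_{L^2(\mu;L^2_tH^\sigma)}\lesssim N^{-\theta'},
\qquad
\|u^{2N}-u^N\|_{L^2(\mu;C^\beta_tH^\sigma)}\lesssim_a N^a
\]
on $[-T,T]$. If $a$ is small, interpolation in time gives a negative power of $N$ in $L^2(\mu;C_tH^\sigma)$. This is summable over dyadic $N$, which proves (i).
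\end{proof}

\subsection{The equation}\label{sec:equation}

\begin{proof}[Proof of Theorem \ref{thm:main}.(iv)]
We now display the cutoff in our notation and write $B^N_s$ and $v^N$. Let $v(t):=S(-t)u(t)$, and fix $t>0$, a component $i$, and a frequency $k$. Negative times are similar. Constants may depend on $t$ and $k$. We have to show that
\begin{equation}\label{defect}
v(t)-\xi-\int_0^t\big(J_sv+B^N_s(v,v)\big)\,ds
\end{equation}
has an $(i,k)$-coefficient which tends to zero in $L^1(\mu)$.

\medskip
\emph{Step 1: Reduction to short intervals.}
Let $N':=N^{C_2}$, where $C_2$ is a large integer. By \eqref{globalrate}, replacing $v$ by $v^{N'}$ in \eqref{defect} causes an error $O(N^{5/2}(N')^{-\theta})=o(1)$. The resulting expression is $\int_0^t(B^{N'}_s-B^N_s)(v^{N'},v^{N'})\,ds$. We split $[0,t]$ into $O(1/\delta)$ intervals of length at most $\delta\sim N^{-1/4}$. By invariance, it suffices to show for $0\le h\le\delta$ that the $(i,k)$-coefficient $Y$ of
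\[
\int_0^h(B^{N'}_s-B^N_s)(v^{N'},v^{N'})\,ds
\]
satisfies
\begin{equation}\label{Ybound}
\|Y\|_{L^2(\mu)}\lesssim N^{-1/2}+(\delta\log N)^{3/2}.
\end{equation}

Since $v^{N'}(s)$ has law $\mu$, we have $\E Y=0$. We insert the expansion \eqref{expansion} of $v^{N'}$ to a sufficiently high order. Up to an error $O(1/N')$ in $L^2(\mu)$, the variable $Y$ becomes a finite sum $\sum_{n\ge1}(Y_n-\E Y_n)$, where $Y_n$ is a sum of coefficients of trees of order $n$ with mixed cutoffs. By \eqref{variance}, the terms with $n\ge3$ are $O((\delta\log N)^{3/2})$.

\medskip
\emph{Step 2: The terms $Y_1$ and $Y_2$.}
Let $(j,q)$ and $(l,k-q)$ be the inputs of the top vertex. The difference of the cutoffs vanishes unless $|q|\gtrsim N$. Since $c_j\ne c_l$, the phase $\Omega_1:=c_ik-c_jq-c_l(k-q)$ satisfies $|\Omega_1|\sim|q|$. Hence $\E|Y_1|^2\lesssim\sum_{|q|\gtrsim N}q^{-2}\lesssim N^{-1}$.

In $Y_2$, the wave $(l,k-q)$ is the output of a second vertex, with inputs $(j',q')$ and $(l',k-q-q')$. The phase of this vertex is $\Omega_2:=c_l(k-q)-c_{j'}q'-c_{l'}(k-q-q')$. Up to constants and cutoffs, the coefficient of $\widehat\xi_j(q)\widehat\xi_{j'}(q')\widehat\xi_{l'}(k-q-q')$ is
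\[
\mathcal I=\frac1{i\Omega_1}\int_0^he^{i\Omega_2s}\big(e^{i\Omega_1h}-e^{i\Omega_1s}\big)\,ds,
\qquad
|\mathcal I|\lesssim\frac1{|q|}\Big(\frac1{\langle\Omega_2\rangle}+\frac1{\langle\Omega_1+\Omega_2\rangle}\Big).
\]
Since $c_{j'}\ne c_{l'}$, we have $\sum_{q'}|\mathcal I|^2\lesssim q^{-2}$. Thus the component of $Y_2$ in the third Wiener chaos has variance $O(1/N)$.

Since $j'\neq l'$, the component in the first chaos comes from pairing $(j,q)$ with one of the inner leaves. By symmetry, let $(j',q')=(j,-q)$. Then $\Omega_1+\Omega_2=(c_i-c_{l'})k$ does not depend on $q$. It follows that $\mathcal I=\alpha/q+O(q^{-2})$, where $\alpha$ is bounded and independent of $q$. The product of the cutoffs differs by $O(1/|q|)$ from its value at $k=0$, which is even in $q$. The leading terms therefore cancel, and the sum over $q$ is $O(1/N)$. This proves \eqref{Ybound}.
\end{proof}

\subsection{Uniqueness}\label{sec:unique}

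\begin{proof}[Proof of Theorem \ref{thm:unique}]
\emph{Step 1: Convergence of the Picard terms.}
Fix $n\ge1$ and $0<h\le T_0$. Let $v_j^0$ and $v_j^1$ be the Picard terms at time $h$ for two cutoffs, with the same $N$ and with $\lambda=1$. Set $a:=1/(16n)$ and $\delta:=2\pi/7$. We apply Proposition \ref{prop:compare} and \eqref{expansion} to the systems with coefficients $(\lambda B,\lambda^2J)$, where $N^{-a}/2\le\lambda\le N^{-a}$. The constants are uniform in $\lambda$. For a sufficiently large $m\ge n$, we obtain
\[
\Big\|\sum_{j=0}^m\lambda^j(v^1_j-v^0_j)\Big\|_*\lesssim_nN^{-1/8}
\]
for all $\lambda$ in this range. By Lagrange interpolation, the coefficient of $\lambda^n$ is $O(N^{an-1/8})$. As in the proof of \eqref{rate}, the limit $u_n$ therefore exists, does not depend on the cutoff, and satisfies
\begin{equation}\label{picardrate}
\|u^N_n(h;\xi)-u_n(h;\xi)\|_*\lesssim_nN^{-1/16}.
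\end{equation}

\medskip
\emph{Step 2: Proof of \eqref{davie}.}
By invariance and the group property, we may take $t=0$. Choose a dyadic $N\sim h^{-8m}$. By \eqref{rate} and \eqref{picardrate}, we can replace $u$ by $u^N$ and $u_n$ by $u^N_n$ with an error $O(h^{m/2})$. The claim then follows from \eqref{expansion} with $\lambda=1$ and $\delta\in[h,2h]$.

\medskip
\emph{Step 3: The converse.}
Let $u$ be a process as in the statement. Since $u(s)$ has law $\mu$, Step 2 and the assumption give $\|u(s+h)-\Phi_hu(s)\|_*\lesssim h^{100}$ uniformly in $s$. For $0<t\le\min(T,T_0)$ and $h=t/M$ with a large integer $M$, Lemma \ref{lem:stable} yields
\[
\|u(t)-\Phi_tu(0)\|_*
\le\sum_{j=1}^M\big\|\Phi_{t-jh}u(jh)-\Phi_{t-jh}\Phi_hu\big((j-1)h\big)\big\|_*
\lesssim Mh^{100/96}.
\]
The right-hand side tends to zero as $M\to\infty$. Iterating this argument covers $[0,T]$.
\end{proof}

\subsection{The real line}

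The substitution $u\mapsto R^{1/2}u(Rt,Rx)$ transforms the problem with period $2\pi R$ into the problem on $\T$ with coefficients $(R^{1/2}B,RJ)$. Hence our results apply to all periods $2\pi R$ with dyadic $R$.

\begin{lemma}[Finite speed of propagation]\label{lem:speed}
Let $\xi$ and $\xi'$ be periodic white noises on the same probability space, with possibly different periods of this form. If they agree on $(-b,b)$, then the corresponding solutions almost surely agree on $\{|x|+c_*|t|<b\}$.
\end{lemma}

\begin{proof}
Since the limit does not depend on the cutoff, we may choose $\rho$ in a Gevrey class such that $|\check\rho(x)|+|\check\rho\,'(x)|\lesssim\exp(-|x|^{3/4})$. Let $U$ and $U'$ be obtained by applying $P_N$ to the two truncated solutions. Their difference $w$ satisfies
\[
\partial_tw+A\partial_xw=Jw+P_N^2B(U+U',w).
\]
Fix $0<b'<b$ and $T>0$. For $0\le t\le T$, we use the weight
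\[
\varpi(t,x):=\exp\Big(-\big(N(|x|+c_*t-b')_+\big)^{2/3}\Big).
\]
It is non-increasing along forward characteristics, and $\varpi(t,x)\le\varpi(t,y)\exp((N|x-y|)^{2/3})$. In particular, $P_N$ is uniformly bounded on the corresponding weighted $L^\infty$-space. Integration along characteristics and Gronwall's inequality give
\[
\|\varpi w(t)\|_{L^\infty}\lesssim\|\varpi w(0)\|_{L^\infty}\exp\Big(C\int_0^T\big(1+\|U\|_{L^\infty}+\|U'\|_{L^\infty}\big)\,ds\Big).
\]
By invariance and Bernstein's inequality, the exponent is at most $N^{3/5}$ with probability tending to one.

The difference $\xi-\xi'$ is the derivative of a continuous function which has at most linear growth and vanishes on $(-b,b)$. For $|x|\le(b+b')/2$, we therefore have $|w(0,x)|\lesssim\exp(-cN^{3/4})$ with an almost surely finite constant. For all other $x$, we have $\varpi(0,x)\le\exp(-cN^{2/3})$, while $\|w(0)\|_{L^\infty}\le N$ with probability tending to one. Since $3/5<2/3$, it follows that $w\to0$ in probability, uniformly on the set where $\varpi=1$. The functions $U$ and $U'$ converge to the two solutions in the sense of distributions. Letting $b'\to b$ and $T\to\infty$ proves the claim for $t\ge0$, and negative times are symmetric.
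\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:line}]
By Lemma \ref{lem:speed}, $u^{(R)}$ and $u^{(R')}$ agree on $\{|x|+c_*|t|<\pi R\}$ for $R\le R'$. They therefore define a limit $u(t)=\Phi_t\xi$ on $\R$. On each bounded interval, $u(t)$ agrees with $u^{(R)}(t)$ for large $R$, and hence it is a white noise.

For the group property, fix $s$. The $2\pi R$-periodic white noise obtained from $u(s)$ agrees with $u^{(R)}(s)$ on $\{|x|<\pi R-c_*|s|\}$. We apply Lemma \ref{lem:speed} to these two data, use the periodic group property, and let $R\to\infty$. This gives $\Phi_t\Phi_s\xi=\Phi_{t+s}\xi$ almost surely.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
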